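# Families and Springer's correspondence in every Lusztig series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig proved that the finite group attached to a family of representations of the Weyl group is a canonical quotient of the component group of a special unipotent element. We extend this to the families of all Lusztig series, and hence to all unipotent classes. The quotient becomes a canonical subquotient H/N. It controls the multiplicities of the family in Springer representations and in standard modules of the affine Weyl group. As an application, we determine the restriction of every character sheaf of a simple adjoint group, in large characteristic, to its unipotent support.

## 1. Introduction

### 1.1 Setting

Let G be a simply connected simple complex group, with maximal torus T, roots Φ and Weyl group W. Put $\widetilde W=W\ltimes X^*(T)$.

Let W′ be a finite standard parabolic subgroup of the Coxeter group $W\ltimes\mathbb Z\Phi$. It projects injectively to W. Up to conjugacy, the subgroups so obtained are the Weyl groups of the connected centralizers of semisimple elements of the dual group.

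Fix a family $\mathcal F\subset\operatorname{Irr}W'$, with special member $E_0$. Lusztig [L84] attaches to it a finite group $\mathcal G_{\mathcal F}$ and an embedding $\mathcal F\subset\mathbf X_{\mathcal F}=M(\mathcal G_{\mathcal F})$. Here, for a finite group Δ, M(Δ) is the set of conjugacy classes of pairs (x,σ) with x∈Δ and $\sigma\in\operatorname{Irr}Z_\Delta(x)$. It carries the Fourier pairing. We identify it with the set of irreducible conjugation-equivariant vector bundles on Δ.

The representation $j_{W'}^W(E_0)$ corresponds, under Springer's correspondence, to the trivial local system on a unipotent class C. Every unipotent class arises from some $(W',\mathcal F)$ [L84, 13.3; L09]. Fix u∈C, let $\mathcal B_u$ be its Springer fibre, and put
$$A=\pi_0(Z_G(u)),\qquad V_E=\operatorname{Hom}_{W'}\bigl(E,H^{\rm top}(\mathcal B_u)\bigr)\quad(E\in\mathcal F).$$
Each $V_E$ is an A-module. In our convention the regular class corresponds to the trivial representation of W.

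### 1.2 Previous results

* **The case W′=W.** Let $\bar A$ be the quotient of A by the common kernel of the $V_E$. Lusztig [L12, 0.4, 0.5] proved that $\mathbf X_{\mathcal F}=M(\bar A)$ compatibly with the pairings, and that $V_E\ne0$ exactly when E has a label (1,σ), in which case $V_E=\sigma$. In [L15, 2.4] he describes the restrictions of the unipotent character sheaves to classes with unipotent part in C.
* **The case $|\mathcal G_{\mathcal F}|=|A|$, for groups with connected centre.** One always has $|\mathcal G_{\mathcal F}|\le|A|$ [L84, L09]. When equality holds, Hézard checked case by case that $V_{E_0}$ is trivial. Under the same condition, restriction to C is a bijection from the character sheaves of the family not vanishing on C to Irr A [Ge, GH]. Without that condition the restrictions can be reducible [L15, 1.9].
* **General W′.** Bezrukavnikov and Losev [BL1, Thm. 5.2] realize $\bigoplus_E E\otimes V_E$ in the Grothendieck group of finite-dimensional modules over a W-algebra. This extends the integral case, due to Losev and Ostrik [LO].

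### 1.3 New results

**Theorem 1.** For every $(W',\mathcal F)$ there are subgroups $N\trianglelefteq H\le A$ and a bijection $m:\mathbf X_{\mathcal F}\to M(\Delta)$, where Δ=H/N, with the following properties.

(a) $\Delta\cong\mathcal G_{\mathcal F}$, the map m preserves the Fourier pairing, and $m(E_0)=(1,1)$.

(b) If $E\in\mathcal F$ and m(E)=(x,σ), then
$$V_E\cong\begin{cases}\operatorname{Ind}_H^A\sigma&\text{if }x=1,\\0&\text{if }x\ne1.\end{cases}$$
The representations σ occurring in the first case have trivial common kernel in Δ.

The pair (H,N) is determined up to A-conjugacy by (a) and (b).

If W′=W, then $V_{E_0}$ is trivial, so H=A and $\Delta=\bar A$. This is the situation of [L12, 0.4, 0.5]. The subgroup N always contains the image of Z(G). Since Theorem 1 concerns only Springer's correspondence, it therefore holds for every isogeny type and in every good characteristic.

The next theorem detects the labels with x≠1. Let Q be a maximal reductive subgroup of $Z_G(u)$, so that $A=Q/Q^\circ$. Let $Q_H\subset Q$ be the preimage of H, and $\pi:Q_H\to\Delta$ the projection. For semisimple s∈Q let $M_s=H_*(\mathcal B_u^s)$ be the standard $\widetilde W\times Z_Q(s)$-module at q=1 (see §2.3). For ξ∈M(Δ) and commuting y,z∈Δ, let $\chi_\xi(y,z)$ be the trace of z on the fibre of ξ at y. Write $s^g=g^{-1}sg$.

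**Theorem 2.** One can choose m in Theorem 1, together with a conjugation-invariant function ε on commuting pairs in $Q_H$, so that each ε(s,·) is a linear character, ε(1,·)=1, and
$$\operatorname{tr}\bigl(h,\operatorname{Hom}_{W'}(E,M_s)\bigr)=\sum_{\substack{g\in Q/Q_H\\ s^g,\,h^g\in Q_H}}\varepsilon(s^g,h^g)\,\chi_{m(E)}\bigl(\pi(s^g),\pi(h^g)\bigr)\tag{1}$$
for all $E\in\mathcal F$, all semisimple s∈Q and all $h\in Z_Q(s)$. In particular, if m(E)=(x,σ), the multiplicity of E in $M_s$ is
$$\dim\sigma\cdot\#\{g\in Q/Q_H:\ s^g\in Q_H,\ \pi(s^g)\text{ is conjugate to }x\}.$$

**Theorem 3.** Consider a simple adjoint group over $\overline{\mathbb F}_p$, with p large as in [L92, GH], and any family of character sheaves on it, attached to $(W',\mathcal F)$. The members of the family with nonzero restriction to C are in bijection with Irr(H/N). The member corresponding to σ restricts, up to shift, to the local system $\operatorname{Ind}_H^A\sigma$.

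Theorem 3 removes the hypothesis $|\mathcal G_{\mathcal F}|=|A|$ from the theorem of Geck and Hézard, which is the case H=A, N=1. To my knowledge, these three statements are new for general $(W',\mathcal F)$. I do not compute ε, and I do not treat bad characteristic.

Two examples show why the statement for W′=W has to be modified.

*Example 1.* Take G of type $G_2$, u subregular and $W'=W(A_1\times A_1)$. Then $A=S_3$ and $H^2(\mathcal B_u)=(\mathrm{refl}\otimes1)\oplus(\chi\otimes r)$, where χ is a linear character of W and dim r=2. For the family $\{\chi|_{W'}\}$ we get $V_{E_0}=1\oplus r$. So $H=N=S_2$, which is not normal in A.

*Example 2.* Take $SO_9$ and $W'=W(B_2)\times W(B_2)$. Let $\mathcal F$ be the square of the family {(1;1), (11;∅), (∅;2)}. Then u has Jordan type (5,3,1), with Springer representations (2;2), (22;∅), (∅;4). Restricting these to W′ shows that $V_{E\boxtimes E'}\ne0$ if and only if E=E′. So m is not a product of labellings of the two factors.

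The idea of placing the tensor category of a finite cell inside that of an affine cell is from [BFO]. The idea of studying such a subcategory through its action on a finite set is from [LO], which treats a situation with H=A. The use of positivity in §8 is inspired by [GH, §4].

## 2. Results used

### 2.1 Cells

For W′ or $\widetilde W$, put $C_w=\sum_y(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,y$ in the group ring, and write $C_xC_y=\sum_z h_{x,y,z}C_z$. We use the following facts from [LC, L97].

A two-sided cell c has an asymptotic algebra $J_c$ over ℂ with basis $t_w$, w∈c. It is categorified by a semisimple monoidal category $\mathcal J_c$. Its unit is $1_c=\sum_d t_d$, where d always runs over distinguished involutions. Lusztig's homomorphism, specialized at q=1, is
$$\phi_c(C_x)=\sum_{d,z\in c}h_{x,d,z}\,t_z .$$

From now on c⊂W′ is the cell of $\mathcal F$. Then $\phi_c$ identifies the simple $J_c$-modules with $\mathcal F$, and identifies $J_ct_d$ with the left cell module of d. Each $E\in\mathcal F$ is acted on nontrivially by some $C_w$ with w∈c.

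Let $\mathbf c$ be the two-sided cell of $\widetilde W$ containing c. The a-function and the distinguished involutions of W′ are inherited from $\widetilde W$. The category $\mathcal J_c$ is an indecomposable multifusion category. It is a full subcategory of $\mathcal J_{\mathbf c}$, closed under the tensor product.

### 2.2 Finite cell categories

The group $\mathcal G_{\mathcal F}$ is $(\mathbb Z/2)^n$, $S_3$, $S_4$ or $S_5$. If G is of exceptional type, inspection of the subdiagrams of the affine diagram gives n≤1.

Call $\mathcal F$ *exceptional* if it has exactly two elements. These families come from the representations of degree 512 of $W(E_7)$ and degree 4096 of $W(E_8)$. They have $\mathcal G_{\mathcal F}=\mathbb Z/2$ and labels (1,1), (1,sgn).

* If $\mathcal F$ is not exceptional, $\mathcal J_c$ is equivalent to the category of $\mathcal G_{\mathcal F}$-equivariant vector bundles on the square of a finite set [BFO]. Hence it is Morita equivalent to $\mathrm{Vec}_{\mathcal G_{\mathcal F}}$.
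* If $\mathcal F$ is exceptional, $\mathcal J_c$ is a matrix category over $\mathrm{Vec}^\omega_{\mathbb Z/2}$, where ω is the nontrivial 3-cocycle class [O2].

The groups $S_4$ and $S_5$ each occur for just one family, with W′=W of type $F_4$ and $E_8$ respectively. For these two families, Theorem 1(a),(b) and Theorem 2 are contained in [L12, 0.4, 0.5, 4.2], with H=A, N=1 and ε=1. We exclude them in §§4–6.

### 2.3 The noncommutative Springer resolution

Let e be a nilpotent element attached to $\mathbf c$ by Lusztig's bijection, so that $a(\mathbf c)=\dim\mathcal B_e$. Let Q be its reductive centralizer. Lemma 5 will show that we may take u=exp e.

The Kazhdan–Lusztig–Ginzburg isomorphism identifies $\mathbb Z[\widetilde W]$ with the G-equivariant K-group of the Steinberg variety. We normalize it to be the one induced by [Be]. For semisimple s∈Q, let R be the Zariski closure of ⟨s⟩. The standard module is
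$$M_s=K^R(\mathcal B_e)\otimes_{K^R(\mathrm{pt})}\mathbb C_s\cong H_*(\mathcal B_e^s),$$
with $\widetilde W$ acting by convolution. As a $W\times Z_Q(s)$-module it is the total Springer representation of s·exp e. The lattice acts unipotently on $M_1$, so $M_1|_{W'}$ is isomorphic to the restriction of the Springer representation along W′→W. See [CG, DLP, Ka].

Let $\mathcal A$ be the noncommutative Springer resolution [BMi]. It is a G-equivariant algebra of finite global dimension, finite over the functions on the nilpotent cone, and derived equivalent to $T^*\mathcal B$. Let B be the maximal semisimple quotient of its fibre at e. The group Q acts on B. We use three facts.

**(N1)** [BMi] The derived equivalence identifies $K^R(\mathcal B_e)$ with the Grothendieck group $K^R(B)$ of R-equivariant B-modules. It turns convolution kernels into complexes of equivariant $\mathcal A$-bimodules, and convolution into $\otimes^L_{\mathcal A}$.

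**(N2)** [Be, Thms. 1, 54, 55] The $C_w$ are the classes of the simple perverse equivariant bimodules $\mathcal E_w$. The support of $\mathcal E_w$ is the closure of the orbit attached to the cell of w. For $w\in\mathbf c$, its restriction to G·e is an equivariant bundle, up to a shift depending only on $\mathbf c$. The fibre at e is a simple Q-equivariant B-bimodule $L_w$.

**(N3)** [BL2, §§5, 8], refining [BO]; see also [BKK, §2.4]. The assignment $t_w\mapsto L_w$ comes from a monoidal equivalence between $\mathcal J_{\mathbf c}$ and the category of finite-dimensional Q-equivariant B-bimodules. In particular $B=\bigoplus_{d\in\mathbf c}L_d$.

## 3. Restricting standard modules

Let P be an autoequivalence of a semisimple category with finitely many simple objects y. Put
$$\operatorname{Tr}(P)=\bigoplus_y\operatorname{Hom}(Py,y).$$
Any morphism f:PV→V has a class $[f]\in\operatorname{Tr}(P)$, the sum of its diagonal components in a decomposition of V into simple objects. A functor F equipped with an isomorphism PF≅FP acts on Tr(P) by $[f]\mapsto[PFV\cong FPV\to FV]$.

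For g∈Q let $P_g$ be the twist by g on B-modules. An equivariant bimodule commutes with $P_g$. So by (N3), $\operatorname{Tr}(P_s)$ is a $J_{\mathbf c}$-module, with a commuting action of $Z_Q(s)$.

**Lemma 4.** $M_s\cong\phi_{\mathbf c}^*\operatorname{Tr}(P_s)$ as $\widetilde W\times Z_Q(s)$-modules.

*Proof.* An R-equivariant B-module V comes with a map $P_sV\to V$. Taking its class defines a map
$$K^R(B)\otimes_{K^R(\mathrm{pt})}\mathbb C_s\to\operatorname{Tr}(P_s)$$
which commutes with $J_{\mathbf c}$ and $Z_Q(s)$.

Decompose both sides according to the R-orbits of simple B-modules. An orbit with more than one point contributes zero on the right. It also contributes zero on the left, because some character of R is trivial on its stabilizer but not on s. A fixed simple module admits an equivariant structure, because R is topologically cyclic, and it contributes a line to each side. Hence the map is an isomorphism.

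It remains to compare the actions of $\widetilde W$. For $x\in\widetilde W$ and $d\in\mathbf c$ we have
$$[\mathcal E_x\otimes^L_{\mathcal A}\mathcal E_d]=\sum_z h_{x,d,z}[\mathcal E_z].$$
This holds in the Grothendieck group of complexes supported on $\overline{G\cdot e}$, since that group is free on the $\mathcal E_z$ supported there. Restrict to G·e, take the fibre at e, and sum over d. By (N2) and (N3),
$$[\mathcal E_x\otimes^L_{\mathcal A}B]=\sum_{d,z\in\mathbf c}h_{x,d,z}[L_z]$$
as classes of equivariant $(\mathcal A,B)$-bimodules. Now apply the exact functor $-\otimes_BV$. By (N1) the left side becomes $C_x[V]$. The right side becomes $\phi_{\mathbf c}(C_x)[V]$. ∎

**Lemma 5.** The sum of the isotypic components of $M_s|_{W'}$ belonging to $\mathcal F$ is $1_c\operatorname{Tr}(P_s)$, with W′ acting through $\phi_c$. Moreover exp e∈C, and $\operatorname{Hom}_{W'}(E,M_1)\cong V_E$ for $E\in\mathcal F$.

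*Proof.* If $h_{x,d,z}\ne0$ with $d,z\in\mathbf c$, then z lies in the left cell of d. So $t_z1_c$ equals $t_z$ if d∈c and is zero otherwise. If also x∈W′ and d∈c, then z∈W′ and a(z)=a(d), so z∈c. Therefore
$$\phi_{\mathbf c}(C_x)\,1_c=\phi_c(C_x)\qquad(x\in W').$$
Thus $1_cM_s$ is W′-stable, and W′ acts on it through $\phi_c$.

If w∈c and $h_{w,d,z}\neq0$ with $z\in\mathbf c$, then z lies in the right cell of w. Hence $\phi_{\mathbf c}(C_w)=1_c\,\phi_{\mathbf c}(C_w)$. So every $C_w$ with w∈c kills $M_s/1_cM_s$, and this quotient contains no member of $\mathcal F$. This proves the first assertion.

Next suppose that a member of $\mathcal F$ occurs in $H_*(\mathcal B_{e'})$. Then some $\mathcal E_w$ with w∈c acts nontrivially on $K(\mathcal B_{e'})$, so $e'\in\overline{G\cdot e}$.

This applies to e′=log u. Since $\dim\mathcal B_u=b_{E_0}=a(c)=\dim\mathcal B_e$, the two orbits coincide. Finally, the constituents of $H_*(\mathcal B_e)$ below the top degree are Springer representations of strictly larger orbits [BoM]. So their restrictions to W′ contain no member of $\mathcal F$. ∎

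## 4. The subquotient

Let $\mathcal M$ be the category of modules over the direct factor $\bigoplus_{d\in c}L_d$ of B. Its set of simple objects is a disjoint union of Q-orbits $Y^d$, one for each d∈c.

The category $\mathcal J_c$ acts on $\mathcal M$, and the $P_g$ are autoequivalences of this module category. So Q permutes its indecomposable summands. Fix a summand $\mathcal M_0$, with set of simple objects $Y_0$ and stabilizer $Q_H\subset Q$. Let
$$\mathcal P=\operatorname{End}_{\mathcal J_c}(\mathcal M_0)$$
be the category of module endofunctors. It is a fusion category Morita equivalent to $\mathcal J_c$, and $\mathcal J_c\simeq\operatorname{End}_{\mathcal P}(\mathcal M_0)$ by the double dual theorem [ENO].

**Proposition 6.** The group Q permutes the summands transitively, and each $Y_0\cap Y^d$ is a single $Q_H$-orbit. Every simple object of $\mathcal P$ is isomorphic to $P_g$ for some $g\in Q_H$.

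*Proof.* Since $\mathcal J_c$ is indecomposable, for any d,d′∈c it contains a nonzero bimodule supported on $Y^d\times Y^{d'}$. By equivariance, this bimodule links each point of $Y^{d'}$ to some point of $Y^d$. So every summand meets every $Y^d$, and Q is transitive on the summands. If y and gy both lie in $Y_0$, then $g\in Q_H$. This proves the first sentence.

Let $\mathcal P_0\subset\mathcal P$ be the fusion subcategory whose simple objects are the $P_g$ with $g\in Q_H$. We claim that the restriction functor
$$\mathcal J_c=\operatorname{End}_{\mathcal P}(\mathcal M_0)\longrightarrow\operatorname{End}_{\mathcal P_0}(\mathcal M_0)\tag{2}$$
is fully faithful.

An object $L\in\mathcal J_c$ preserves each summand. Hence $L=\bigoplus_{g\in Q/Q_H}gL^0$, where $L^0$ is the block acting on $\mathcal M_0$. A morphism between the images of $L_1$ and $L_2$ under (2) is a $Q_H$-equivariant bimodule map $L_1^0\to L_2^0$. It extends uniquely to a Q-equivariant map $L_1\to L_2$. This extension is a morphism of $\mathcal J_c$, because $\mathcal J_c$ is full in $\mathcal J_{\mathbf c}$. The claim follows.

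The functor (2) is the dual of the inclusion $\mathcal P_0\to\mathcal P$. Duality exchanges fully faithful and surjective tensor functors [ENO, Prop. 5.3]. So the inclusion is surjective, which means $\mathcal P_0=\mathcal P$. ∎

The isomorphism classes of simple objects of $\mathcal P$ therefore form a finite group Δ, and $g\mapsto P_g$ defines a surjection $\pi:Q_H\to\Delta$. The group $Q^\circ$ is generated by tori, which are divisible. So it has no proper subgroup of finite index, and it lies in ker π. Define
$$H=Q_H/Q^\circ,\qquad N=\ker\pi/Q^\circ .$$

**Lemma 7.** We have $\Delta\cong\mathcal G_{\mathcal F}$. If $\mathcal F$ is not exceptional, then $\mathcal P\simeq\mathrm{Vec}_\Delta$. Otherwise $\mathcal P\simeq\mathrm{Vec}^\omega_{\mathbb Z/2}$.

*Proof.* Write $\mathcal G=\mathcal G_{\mathcal F}$. By §2.2, $\mathcal P$ is dual to $\mathrm{Vec}^\omega_{\mathcal G}$ with respect to an indecomposable module category, where ω=1 unless $\mathcal F$ is exceptional. Such a module category is given by a subgroup S and a 2-cochain ψ with $d\psi=\omega|_S$ [O1]. In the exceptional case this forces S=1, and the assertion follows.

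Suppose ω=1. Since the dual is pointed, S is abelian and normal [Na]. If $\mathcal G$ is elementary abelian, S is a direct factor, so ψ extends to a cocycle on $\mathcal G$. If $\mathcal G=S_3$, then S is cyclic and ψ is a coboundary. In both cases we may twist by an autoequivalence of $\mathrm{Vec}_{\mathcal G}$ and assume ψ=1.

In both cases $\mathcal G=S\rtimes S'$ for some subgroup S′. The dual is then $\mathrm{Vec}_{\widehat S\rtimes S'}$ [Na], and $\widehat S\rtimes S'\cong\mathcal G$. ∎

## 5. The character formula

Write $\operatorname{Tr}_0$ for Tr computed in $\mathcal M_0$. Only summands fixed by s contribute to $1_c\operatorname{Tr}(P_s)$, so
$$1_c\operatorname{Tr}(P_s)=\bigoplus_{g\in Q/Q_H,\ s^g\in Q_H}g\cdot\operatorname{Tr}_0(P_{s^g}).\tag{3}$$

### 5.1 Nonexceptional families

Choose an equivalence $\mathrm{Vec}_\Delta\simeq\mathcal P$ inducing the identity of Δ. It gives an action $x\mapsto\delta_x$ of Δ on $\mathcal M_0$, and $\mathcal J_c$ is the category of Δ-equivariant endofunctors. The spaces $\mathcal T_x=\operatorname{Tr}_0(\delta_x)$ form an equivariant vector bundle $\mathcal T$ on Δ, on which $J_c$ acts.

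We claim that
$$J_c\longrightarrow\Bigl(\bigoplus_x\operatorname{End}\mathcal T_x\Bigr)^\Delta=\operatorname{End}_\Delta(\mathcal T)$$
is an isomorphism. For any finite semisimple category $\mathcal N$ with a Δ-action, taking the classes of the equivariant structure maps gives an isomorphism
$$K_0(\mathcal N^\Delta)\otimes\mathbb C\ \cong\ \Bigl(\bigoplus_x\operatorname{Tr}_{\mathcal N}(x)\Bigr)^\Delta .$$
Indeed, on each orbit of simple objects this says that the irreducible projective characters of the stabilizer form a basis of the twisted class functions. Apply this to $\mathcal N=\operatorname{End}(\mathcal M_0)$. Its simple objects are indexed by $Y_0\times Y_0$, and $\operatorname{Tr}_{\mathcal N}(x)=\operatorname{End}\mathcal T_x$. This proves the claim.

Consequently there is an injection $\mu:\mathcal F\to M(\Delta)$ such that
$$\mathcal T\cong\bigoplus_{E\in\mathcal F}E\otimes\mu(E).\tag{4}$$

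For $s\in Q_H$ let $\ell_s$ be the line $\operatorname{Hom}_{\mathcal P}(P_s,\delta_{\pi(s)})$. The nonzero elements of these lines form a central extension of $Q_H$. If h commutes with s, let ε(s,h) be the scalar by which conjugation by h acts on $\ell_s$. This function has the properties listed in Theorem 2. Composition gives an isomorphism
$$\operatorname{Tr}_0(P_s)\cong\ell_s\otimes\mathcal T_{\pi(s)},\tag{5}$$
compatible with $J_c$ and with conjugation by $Q_H$.

### 5.2 Exceptional families

The category $\mathrm{Vec}^\omega_{\mathbb Z/2}$ has no module category of rank one. So Δ acts freely on $Y_0$, and each $Y_0\cap Y^d$ has two points. Put $\mathcal T_1=\mathbb C[Y_0]$, and $\mathcal T_x=0$ for x≠1.

The two Δ-eigenspaces of $\mathcal T_1$ are $J_c$-modules on which each $t_d$ has rank one. Since $J_c$ is a matrix algebra over $\mathbb C[\mathbb Z/2]$, they are simple. The diagonal component of $\mathcal J_c$ at d is also $\mathrm{Vec}^\omega_{\mathbb Z/2}$, so its nontrivial simple object interchanges the two points of $Y_0\cap Y^d$. It therefore has opposite nonzero traces on the two eigenspaces, which are thus not isomorphic.

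Hence (4) holds, with $\mu(\mathcal F)=\{(1,1),(1,\mathrm{sgn})\}$. If π(s)=1, define $\ell_s$ and ε as before, with $\delta_1=\mathrm{id}$. Then (5) holds. If π(s)≠1, then $\operatorname{Tr}_0(P_s)=0$, and we put ε(s,·)=1.

### 5.3 Conclusion

Lemma 5 and (3)–(5) give formula (1) with μ in place of m. Setting s=1 gives the formula for $V_E$ in Theorem 1(b), again with μ in place of m.

Since $E_0$ occurs in the restriction of $j_{W'}^W(E_0)$, the module $V_{E_0}$ contains the trivial representation of A. By Frobenius reciprocity, $\mu(E_0)=(1,1)$.

It remains to extend μ to a bijection m preserving the pairing, and to prove the assertion on kernels. For exceptional families both are now clear.

## 6. Comparison with Lusztig's labels

Assume that $\mathcal F$ is not exceptional. By (4),
$$t_d\mathcal T\cong\bigoplus_E\,[J_ct_d:E]\ \mu(E).\tag{6}$$
The left side can be computed directly. Let $y\in Y_0\cap Y^d$ have stabilizer S⊂Δ. The lines $\operatorname{Hom}(\delta_xy,y)$, x∈S, define a central extension of S, and hence a conjugation-equivariant line bundle on S. By Proposition 6, $t_d\mathcal T$ is induced from this line bundle.

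We compare this with the left cell modules, which are exactly the constructible representations [L86b].

### 6.1 The group $S_3$

Every subgroup of $S_3$ has trivial Schur multiplier. So (6) is one of the following bundles, where $g_i$ has order i and dim r=2.

| S | $t_d\mathcal T$ |
|---|---|
| $S_3$ | $(1,1)+(g_2,1)+(g_3,1)$ |
| $\mathbb Z/2$ | $(1,1)+(g_2,1)+(1,r)$ |
| $\mathbb Z/3$ | $(1,1)+(1,\mathrm{sgn})+2(g_3,1)$ |
| 1 | $(1,1)+(1,\mathrm{sgn})+2(1,r)$ |

In Lusztig's labelling, $\mathcal F$ consists of the five pairs appearing in this table, except that (1,sgn) is absent in type $G_2$. The first two rows, read in his labelling, both occur as left cell modules.

These are the only multiplicity-free rows, so μ preserves or interchanges them. We know that μ is injective and fixes (1,1). It follows that μ is either Lusztig's labelling or its composite with the transposition of (1,r) and $(g_3,1)$.

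That transposition preserves the Fourier matrix. Indeed, both elements pair to 1/3 with (1,1) and (1,sgn), to 0 with the two pairs over $g_2$, and to −1/3 with the two remaining pairs over $g_3$. Both have self-pairing 2/3.

So μ extends to the required m. Also $(1,r)\in\mu(\mathcal F)$, and r is faithful.

### 6.2 Elementary abelian groups

We use the following description [L84, Ch. 4; L86b]. Consider an irreducible factor of W′ whose family has group $(\mathbb Z/2)^r$.

* The set $\mathbf X$ is the $\mathbb F_2$-space of even subsets of {1,…,2r+2}, modulo complementation. The Fourier pairing is $2^{-r}(-1)^{(I,I')}$, where $(I,I')=|I\cap I'|\bmod2$.
* The family consists of the *balanced* subsets, those with equally many odd and even elements. The special representation corresponds to 0.
* The left cell modules are exactly the sums $\bigoplus_{E\in\Lambda}E$, where Λ is the span of the arcs of a noncrossing perfect matching of the 2r+2 points on a circle.

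For reducible W′, take orthogonal sums and products. Then $\mathbf X=\mathbf X_{\mathcal F}$ has dimension 2n, where $|\Delta|=2^n$. We call the resulting n-dimensional spaces Λ *cell subspaces*. They cover $\mathcal F$. The elements $p_k=\{k,k+1\}$, 1≤k≤2r, taken over all factors, form a basis of $\mathbf X$.

On $M(\Delta)=\Delta\oplus\widehat\Delta$ define a quadratic form κ by $(-1)^{\kappa(x,\sigma)}=\sigma(x)$. Its polar form gives the Fourier pairing. Let β be the commutator pairing of the central extension of S described after (6). Then (6) says
$$\mu(\Lambda)=\{(x,\sigma):x\in S,\ \sigma|_S=\beta(x,\cdot)\}.$$
Thus the image of each cell subspace is a subspace on which κ vanishes.

**Lemma 8.** The map μ extends to a symplectic isomorphism $m:\mathbf X\to M(\Delta)$.

*Proof.* *Step 1: μ is linear on each cell subspace Λ.* Two arcs that border a common region of the disc can be re-paired to give another noncrossing matching. Let Λ′ be its cell subspace. Then Λ∩Λ′ is the hyperplane of those unions of arcs that contain both of the two arcs or neither.

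In each factor, this adjacency relation on the r+1 arcs defines a connected graph. Spanning trees give n hyperplanes of the form Λ∩Λ′ whose intersection is zero. By injectivity, their images μ(Λ)∩μ(Λ′) are n hyperplanes of μ(Λ) whose intersection is zero. Use the equations of these hyperplanes as $\mathbb F_2$-coordinates on Λ and on μ(Λ). In these coordinates μ is the identity.

*Step 2: extension.* Let m be the linear map with $m(p_k)=\mu(p_k)$. Every cell subspace is spanned by arcs {i,j} with i<j≤2r+1 and j−i odd. For such an arc,
$$\{i,i+1,\dots,j\}=p_i+p_{i+2}+\dots+p_{j-1}=\{i,j\}+p_{i+1}+p_{i+3}+\dots+p_{j-2}.$$
The terms of each of the two sums lie in a single cell subspace. Step 1 therefore gives μ({i,j})=m({i,j}). Applying Step 1 again, m=μ on all of $\mathcal F$.

*Step 3: the form.* The $p_k$ with k odd span a cell subspace, and those with k even span a complementary one. Their images under μ meet only in 0, so m is bijective.

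Let b be the pullback of the symplectic form. It is nondegenerate and vanishes on each cell subspace. Two basis vectors lie in a common cell subspace unless they are consecutive in one factor, so b vanishes on all other pairs of basis vectors.

The elements $p_{k+1}$ and $\{k,k+3\}=p_k+p_{k+1}+p_{k+2}$ also lie in a common cell subspace. Hence $b(p_k,p_{k+1})=b(p_{k+1},p_{k+2})$. By nondegeneracy this common value is 1 in every factor. So b=( , ). ∎

Transport κ to $\mathbf X$ by m. It vanishes on $\mathcal F$.

**Lemma 9.** Let $U\subset\mathbf X$ be a subspace on which κ vanishes. The coset v+U meets $\mathcal F$ in each of the following cases:

(i) dim U=n;

(ii) dim U=n−1, $v\in U^\perp$ and κ(v)=0.

*Proof.* We use induction on n, the case n=0 being trivial. Take $p_1,p_2$ in a nontrivial factor, so that $(p_1,p_2)=1$.

Suppose both lie in $U^\perp$. Then we are in case (ii), and they form a basis of $U^\perp/U$. The zeros of κ on this plane are $0,p_1,p_2$, and all three lie in $\mathcal F$.

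Otherwise one of them, say p, is not in $U^\perp$. After changing v by an element of U, we may assume $v\in p^\perp$. The space $p^\perp/\langle p\rangle$ is a space of the same kind, obtained by deleting the two points of p. The image $\bar U$ of $U\cap p^\perp$ has dimension dim U−1, and the hypotheses pass to $\bar U$ and $\bar v$.

By induction, $\bar v+\bar U$ contains a balanced element. Both of its preimages in $p^\perp$ are balanced, and one of them lies in v+U. ∎

Put $\Omega=m^{-1}(\{1\}\times\widehat\Delta)$. Apply (i) to Ω, and (ii) to each hyperplane of Ω. We obtain:
$$\text{every coset of }\Omega\text{ meets }\mathcal F,\quad\text{and}\quad\Omega\cap\mathcal F\text{ spans }\Omega.\tag{7}$$
The second statement is the assertion on kernels in Theorem 1(b). This completes the proof of Theorem 1(a),(b) and of Theorem 2.

## 7. Uniqueness of (H,N)

Let (H,N) satisfy (a) and (b). Then $V_{E_0}=\mathbb C[A/H]$. The centre of G acts trivially on every $V_E$, so by (b) its image lies in N. We may therefore pass to the adjoint group, where A is abelian or is one of $S_3,S_4,S_5$.

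If A is abelian, or if $V_{E_0}$ is trivial, then
$$H=\ker V_{E_0},\qquad N=\bigcap_{E\in\mathcal F}\ker V_E .$$

Otherwise G is of exceptional type and H is a proper subgroup of $A=S_k$, k≤5. By §2.2, Δ is 1, ℤ/2 or $S_3$. Subgroups of these symmetric groups are determined up to conjugacy by their permutation characters, since nonconjugate subgroups of equal order contain different cycle types. So H is determined up to conjugacy. This settles the case Δ=1.

If $\Delta=S_3$, then H is isomorphic to $S_3$, $S_3\times S_2$ or $S_4$. Each has a unique normal subgroup with quotient $S_3$.

If Δ=ℤ/2, then $\mathbb C[A/N]=\bigoplus_EV_E$ determines N up to A-conjugacy. Two distinct subgroups of index two in H can be A-conjugate only if H is a Klein four-group. In that case they are conjugate under the normalizer of H. This proves Theorem 1. ∎

## 8. Proof of Theorem 3

Now let G be simple and adjoint over $\overline{\mathbb F}_p$, with p large. The character sheaves of the family are indexed as $\mathcal K_x$, $x\in\mathbf X_{\mathcal F}$. They vanish on every unipotent class C′≠C with dim C′≥dim C [L92, 10.7]. Each $\mathcal K_x|_C$ is a shifted local system [L15, 0.2]. Let $\tau_x$ be the corresponding character of A.

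The principal series members of the family are the $\mathcal K_E$ with $E\in\mathcal F$. The stalk of $\mathcal K_E$ at u is $\operatorname{Hom}_{W'}(E,H^*(\mathcal B_u))$ [L86a, §2]. By Lemma 5, $\tau_E$ is the character of $V_E$.

### 8.1 Exceptional types

The families with group $S_3$ in $G_2$, $S_4$ in $F_4$ and $S_5$ in $E_8$ satisfy $|\mathcal G_{\mathcal F}|=|A|$. For them the statement is the theorem of [Ge, GH].

By the generalized Springer correspondence, a character sheaf outside the principal series vanishes on all unipotent elements, apart from one cuspidal sheaf in each of these three families.

In every other family, either |Δ|≤2, or $\Delta=S_3$ and $|\mathcal F|=5$. By Theorem 1(b) and §6.1, every pair (1,σ) then lies in $m(\mathcal F)$. So the theorem follows from Theorem 1(b).

### 8.2 Classical types

Here A is abelian, and we use the notation of §6.2. Choose a split Frobenius map F for a sufficiently divisible power q of p, fixing u and acting trivially on A. For a∈A let $u_a\in C^F$ be the corresponding twist of u, and $\Gamma_a$ its generalized Gelfand–Graev character. Let D denote Alvis–Curtis duality. We use the following facts.

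1. The irreducible characters of $G^F$ in the family are $\rho_y$, $y\in\mathbf X$, and $R_x=2^{-n}\sum_y(-1)^{(x,y)}\rho_y$ is a characteristic function of $\mathcal K_x$ [L84, Sh].
2. If $\mathcal K_x|_C\neq0$, its constituents lie in one block of the generalized Springer correspondence, attached to a Levi subgroup $G_1$. With $2b=\dim G-\dim C-\dim Z(G_1)$, one has $R_x(u_a)=\zeta q^b\tau_x(a)$, where |ζ|=1 and ζ is independent of a [L86a, §§2–3].
3. The function $D\Gamma_a$ is supported on unipotent classes whose closure contains C. If Y is a characteristic function of a local system on C in the above block, extended by zero, then $\langle Y,D\Gamma_a\rangle=\zeta'q^{-b}Y(u_a)$. Here ζ′ is a root of unity depending only on the block [L92; Ge, (2.4)].

Put $f_a(x)=\langle R_x,D\Gamma_a\rangle$. Only C contributes to this scalar product, so
$$f_a(x)=\zeta_x\,\tau_x(a),\qquad|\zeta_x|=1,\tag{8}$$
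with $\zeta_x$ independent of a.

On the other hand,
$$f_a(x)=2^{-n}\sum_y(-1)^{(x,y)}n_a(y),\qquad n_a(y)=\langle D\rho_y,\Gamma_a\rangle.\tag{9}$$
We claim that $n_a(y)\ge0$. We have $DR_{E_0}=R_{E_0\otimes\mathrm{sgn}}$, and $E_0\otimes\mathrm{sgn}$ is special. So both $R_{E_0}$ and its dual are positive combinations of the characters of a family. Since D permutes irreducible characters up to sign, each $D\rho_y$ is an actual character. This proves the claim.

For l∈Ω write $m(l)=(1,\sigma_l)$. By Theorem 1(b), for $E\in\mathcal F$ we have
$$\tau_E(a)=\begin{cases}[A:H]\,\sigma_E(a)&\text{if }E\in\Omega\text{ and }a\in H,\\0&\text{otherwise.}\end{cases}\tag{10}$$

Suppose a∉H. Then $f_a(0)=0$, so all $n_a(y)$ vanish by (9). Hence $\tau_x(a)=0$ for every x.

Suppose a∈H. Then $f_a(0)=[A:H]$, and $|f_a(l)|=f_a(0)$ for $l\in\Omega\cap\mathcal F$. By (9) and positivity, the function $y\mapsto(l,y)$ is constant on the support of $n_a$. By (7) the same holds for all l∈Ω. So there is a character $\theta_a$ of Ω such that
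$$f_a(x+l)=\theta_a(l)f_a(x)\qquad(x\in\mathbf X,\ l\in\Omega).$$

By (7), every coset of Ω other than Ω itself contains a member of $\mathcal F$, and $f_a$ vanishes at that member by (10). Hence $\tau_x=0$ for x∉Ω.

For l∈Ω and a∈H, (8) gives
$$\tau_l(1)=|f_1(l)|=[A:H],\qquad\frac{\tau_l(a)}{\tau_l(1)}=\frac{\theta_a(l)}{\theta_1(l)}.$$
The last expression is multiplicative in l. By (10) it equals $\sigma_l(a)$ for l in the spanning set $\Omega\cap\mathcal F$, and therefore for all l∈Ω. Thus $\tau_l$ is the character of $\operatorname{Ind}_H^A\sigma_l$. Since $l\mapsto\sigma_l$ is a bijection from Ω to Irr Δ, Theorem 3 follows. ∎
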